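\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathbf d}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}

\title{Characterizing symmetric spaces by one relation among their Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

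\begin{document}

\begin{abstract}
We prove that if a closed negatively curved manifold of dimension $n\geq 3$ is not locally symmetric, then the Lyapunov spectra of its closed geodesics are dense in a neighborhood of the Liouville spectrum in $\R^{n-1}$. Hence any one nontrivial analytic relation among the periodic exponents forces local symmetry. This strengthens a theorem of Butler, which prescribes all ratios of exponents and assumes the homotopy type of a locally symmetric space. A linear relation is shown to produce a proper Lie algebra of formal Hamiltonian symmetries of the space of geodesics, and such an algebra can exist only in the locally symmetric case.
\end{abstract}
\maketitle

\section{Introduction}

Closed negatively curved locally symmetric spaces can be recognized from their geodesic flows in several ways. They are the only closed negatively curved manifolds with smooth horospherical foliations, by work of Benoist, Foulon and Labourie \cite{BFL} and Besson, Courtois and Gallot \cite{BCG}. Katok \cite{Kat} conjectured that they are also the only ones whose Liouville measure has maximal entropy, and proved this for surfaces. After local results of Flaminio \cite{Fla} and Humbert \cite{Hum}, a proof in higher dimensions appeared in a recent preprint of OpenAI \cite{OAI}. Our subject is a finer invariant than the entropy, the Lyapunov exponents of the closed geodesics.

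Let $Y$ be a closed connected $C^\infty$ Riemannian manifold of negative curvature and dimension $n$. Write $g^t$ for its geodesic flow and $m_Y$ for the Liouville measure. An ergodic invariant probability measure $\mu$ has $n-1$ positive Lyapunov exponents, which we list in increasing order as a vector
\[
\vec\la(\mu)=(\la_1(\mu),\dots,\la_{n-1}(\mu))\in\R^{n-1}.
\]
The remaining exponents are their negatives and $0$. For the measure on a periodic orbit $p$ of length $\ell(p)$ we write $\vec\la(p)$. Thus the numbers $e^{\ell(p)\la_i(p)}$ are the moduli of the unstable eigenvalues of the Poincar\'e map.

If $X$ is locally symmetric then all of these vectors equal a single vector $\vec\la(X)$. Butler \cite[Theorem 1.1]{Bu2} proved a converse for $n\geq3$: if $Y$ is homotopy equivalent to $X$ and each $\vec\la(p)$ is a multiple of $\vec\la(X)$, then $Y$ is homothetic to $X$. He conjectured that local symmetry follows without the homotopy equivalence, having shown this when $X$ has constant curvature \cite{Bu1}. His hypothesis confines the periodic spectra to one particular line in $\R^{n-1}$. The hypothesis of Katok's conjecture confines them to one particular hyperplane, since it says that $\sum_i\la_i(p)$ does not depend on $p$. Our main theorem shows that any nowhere dense set will do.

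\begin{thm}\label{main}
Let $Y$ be a closed negatively curved Riemannian manifold of dimension $n\geq 3$. If $Y$ is not locally symmetric, then the vectors $\vec\la(p)$, as $p$ ranges over the periodic orbits of $g^t$, are dense in a neighborhood of $\vec\la(m_Y)$ in $\R^{n-1}$.
\end{thm}

So the closure of the set of periodic spectra is either a point or a set with nonempty interior. No pinching and no topological assumption is made.

\begin{cor}\label{relation}
Let $Y$ be closed and negatively curved, $n\geq3$. Suppose that some real analytic function $f\not\equiv0$ on $(0,\infty)^{n-1}$ vanishes at $\vec\la(p)$ for all but finitely many periodic orbits $p$. Then $Y$ is locally symmetric. In particular this is so if one exponent $\la_i(p)$, or one ratio $\la_i(p)/\la_j(p)$ with $i\neq j$, is independent of $p$.
\end{cor}

Butler's hypothesis fixes every ratio. The multiplicities in $\vec\la(X)$ determine the universal cover of $X$ up to homothety, so Corollary \ref{relation} contains his conjecture and, by Mostow rigidity, his theorem. It also contains the entropy rigidity theorem of \cite{OAI}. Because Theorem \ref{main} locates an interior point, a single inequality is enough as well.

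\begin{cor}\label{inequality}
Let $Y$ be closed and negatively curved, $n\geq3$. If a nonzero linear functional $f$ on $\R^{n-1}$ satisfies $f(\vec\la(p))\leq f(\vec\la(m_Y))$ for every periodic orbit $p$, then $Y$ is locally symmetric.
\end{cor}

This may be compared with Connell's theorem \cite{Con}, where the least exponent is as small as the upper curvature bound allows. Theorem \ref{main} itself is a nonlinear counterpart of Benoist's theorem \cite{Ben} that the limit cone of a Zariski dense subgroup of a semisimple group has nonempty interior.

The general plan of our proof is due to \cite{OAI}. From that work we take the ideas of studying the polynomial relations among jets of stable leaves, forming a transitive algebra of formal symmetries and analyzing it by Cartan--Guillemin theory. We also take from it the idea of realizing formal translations by sampling on expanding plaques and then contradicting the geometry at infinity. In \cite{OAI} the entropy hypothesis supplies continuous volume forms and a trace identity for the symmetries. For a general relation neither is available. We work instead with the measurable Oseledets splitting and an arbitrary reduction of its holonomy, and we use the flip $v\mapsto-v$ and the topology of the sphere in place of the trace identity. No result of \cite{OAI} is assumed.

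Our leafwise coordinates are a form of nonstationary normal coordinates \cite{GK,KS}. Their transport along leaves is modeled on the measurable connections of Eskin and Mirzakhani \cite{EM}, and jets of leaves are used in a related way in \cite{EPZ}. The arguments with Stokes' theorem and with the topology of spheres follow ideas of \cite{BFL,Ham} and \cite{BG} respectively.

The paper is organized as follows. Section \ref{sec:prelim} constructs formal coordinates along stable and unstable leaves. In Section \ref{sec:core} we state the core Theorem \ref{core} and deduce Theorem \ref{main} from it. Sections \ref{sec:symmetries}, \ref{sec:smooth} and \ref{sec:algebra} prove Theorem \ref{core}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k=n-1\geq2$, $M=T^1Y$, $\Gamma=\pi_1(Y)$ and $\la_i=\la_i(m_Y)$. We fix $a>0$ such that the curvature is at most $-a^2$.

\subsection{The space of geodesics}\label{geodesics}
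Let $\alpha$ be the contact form and $\iota$ the flip. The strong leaves $\W^s(v)$, $\W^u(v)$ are uniformly $C^\infty$. We give them the metrics of the corresponding horospheres, and write $\W^s_\loc(v)$, $\W^u_\loc(v)$ for plaques of a fixed small radius.

Let $N=T^1\tilde Y/\R$ be the space of oriented geodesics, with its symplectic form $\omega=d\alpha$ and splitting $TN=E^u\oplus E^s$. The flip commutes with $\Gamma$, exchanges $E^u$ and $E^s$, and reverses $\omega$. A fiber $S^k$ of $T^1\tilde Y$ maps to $N$ by a homotopy equivalence, so $N$ is simply connected. On this sphere $\iota$ is the antipodal map and $E^u\cong TS^k$.

We use the same letter for a vector and its geodesic. The endpoints $(v_+,v_-)$ identify $N$ with the pairs of distinct points of $\p\tilde Y$. The leaves $\W^s(v)$ and $\W^u(v)$ embed in $N$ as the Lagrangians on which $v_+$, respectively $v_-$, is constant. By absolute continuity the Liouville measure class on $N$ is a product. \emph{Almost every pair} means almost every $v$ and almost every $w$ in $\W^s(v)$ or $\W^u(v)$. This notion is symmetric in $v$ and $w$.

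An object on $N$ is \emph{invariant} if it is $\Gamma$-invariant, or equivalently if it comes from a flow invariant object on $M$. For a function $f$ on $N$, let $|f|_{r,v}$ be the norm of the $r$-jet of its lift at $v\in T^1\tilde Y$. It depends on the vector $v$, and $|f|_{r,g^tv}\leq C_re^{C_r|t|}|f|_{r,v}$.

Let $w\in\W^s(v)$ and $z\in\W^u(v)$ with $z_+\neq w_-$. They span a \emph{quadrilateral}: the geodesic $(z_+,w_-)$ contains vectors $z'\in\W^s(z)$ and $z''\in\W^u(w)$, and $z'=g^\sigma z''$ for a number $\sigma$. Up to sign, $\sigma$ is the cross ratio \cite{Ot}, given in terms of Gromov products by
\begin{equation}\label{cross}
2\big[(v_+|v_-)+(z_+|w_-)-(v_+|w_-)-(z_+|v_-)\big].
\end{equation}
In particular, for fixed $z\neq v$ we have $|\sigma|\to\infty$ as $w_-$ tends to $v_+$ or to $z_+$.

We will use the following theorem. See \cite{Ru} for a correction in the Cayley case.

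\begin{thm}[\cite{BFL,BCG}]\label{BFL}
If $E^u$ and $E^s$ are $C^\infty$, then $Y$ is locally symmetric.
\end{thm}

\subsection{Frames}
Let $\OO_v$ be the ring of formal power series on $N$ at $v$. Call $v$ \emph{regular} if the conclusion of the two-sided Oseledets theorem for $m_Y$ holds at $v$ in the bundle of $r$-jets of functions on $N$, for every $r$. A series $f\in\OO_v$ is \emph{homogeneous of weight $\nu$} if for every $r$
\[
|f|_{r,g^tv}\leq e^{-\nu t+o(|t|)}\qquad\text{as } t\to\pm\infty.
\]
Weights add under products and Poisson brackets. At a regular point every jet is a sum of jets of homogeneous series. The usual inductive proof of the Darboux theorem, with homogeneous components taken at each step, then shows the following. Any Poisson commuting homogeneous series with independent differentials can be completed to formal coordinates $\zeta=(x,y)$ such that $\omega=\sum dy_i\wedge dx_i$, $x_i$ has weight $\la_i$, and $y_i$ has weight $-\la_i$.

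We call such a $\zeta$ a \emph{frame} at $v$. Its Euler field
\[
\mathcal E_v=\sum\la_i(x_i\p_{x_i}-y_i\p_{y_i})
\]
does not depend on the frame. We write $\zeta_t=(e^{\la_it}x_i,e^{-\la_it}y_i)$ for the rescaled frame.

A \emph{jet along} a leaf is a smooth function near the leaf, modulo those that vanish on it to infinite order.

\begin{lem}\label{continuation}
Let $v$ be regular and let all weights in $f\in\OO_v$ be at least $\nu$.
\begin{enumerate}
\item There is a unique jet $f^s$ along $\W^s(v)$, with Taylor series $f$ at $v$, such that for each $r$ we have $|f^s|_{r,w}\leq e^{-\nu t+o(t)}$ as $t\to+\infty$, uniformly for $w\in\W^s(g^tv)$ at bounded distance from $g^tv$.
\item Let $\tilde f$ represent $f^s$. Then $|\tilde f|_{r,q}\leq e^{-\nu t+o(t)}$, uniformly for $w$ in a compact subset of $\W^s(v)$ and $q\in\W^u(g^tw)$ at bounded distance from $g^tw$.
\end{enumerate}
\end{lem}

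\begin{proof}
(1) For an integer $m\geq0$ let $f_m$ be the Taylor polynomial of $f$ of degree $R$ in a uniform chart transverse to the flow at $g^mv$. Its $C^{R+1}$ norm is at most $e^{-\nu m+o(m)}$, and $f_{m+1}-f_m$ vanishes to order $R$ at $g^mv$. For $m\geq t$ the point $g^{m-t}w$ is within $O(e^{-a(m-t)})$ of $g^mv$. Hence, once it lies in the chart,
\begin{equation}\label{telescope}
|f_{m+1}-f_m|_{r,w}\leq e^{-\nu m+o(m)}\,e^{(C_r-(R-r)a)|m-t|}.
\end{equation}
For large $R$ this is summable, so the $r$-jets of $f_m$ converge along the leaf and the limit has the stated bound. The same estimate applies to the difference of Taylor polynomials of two large degrees, and to $f'-f_m$ for any jet $f'$ with the stated properties. So the limit is independent of $R$ and unique.

(2) Put $f_0=\tilde f$. For $m>0$ let $f_m$ be a function near $g^mw$ with the same $R$-jet as $f^s$ along the stable plaque and with $C^{R+1}$ norm at most $e^{-\nu m+o(m)}$. For $m\leq t$ the point $g^{m-t}q$ is within $O(e^{-a(t-m)})$ of this plaque. So \eqref{telescope} holds at $q$, and we sum over $m\leq t$.
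\end{proof}

In the same way, series with weights bounded above continue to jets $f^u$ along $\W^u(v)$. By uniqueness, continuation respects products and Poisson brackets, and it does not depend on the regular base point in the leaf.

Thus a frame continues to a symplectic chart $\zeta^s$ along $\W^s(v)$. The bound in (1) shows that $x^s=0$ on the leaf. A series with weights bounded below lies in $\R[y][[x]]$, and its continuation is the same series in $\zeta^s$. Near $g^tv$ the chart $\zeta^s_t$ and its inverse have jets of size $e^{o(t)}$. So on the leaf it is injective on a ball of radius $e^{-o(t)}$, whose image contains a ball of radius $e^{-o(t)}$. Letting $t\to\infty$ shows that $y^s:\W^s(v)\to\R^k$ is a diffeomorphism. The same statements hold for $\zeta^u$, with $x$ and $y$ exchanged.

Fix an invariant measurable choice of frames on $T^1\tilde Y$. We call a set of regular points of $M$ \emph{bounded} if on it, for each $r$, the continuations of the chosen frames have bounded $r$-jets on both local plaques. There are bounded sets of measure arbitrarily close to $1$. While $g^tv$ lies in a bounded set, the changes of coordinates between $\zeta_t$ and the chosen frame at $g^tv$ have Taylor coefficients of size $e^{o(t)}$.

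\subsection{Transport}\label{transport}
Let $\zeta$ be a frame at $v$ and let $w\in\W^s(v)$ be regular. Expand each coordinate of $\zeta^s$ at $w$ and keep only the component of the original weight, which is the lowest one that can occur. This preserves the Darboux relations, so it defines a frame $\zeta^w$ at $w$, the \emph{transport} of $\zeta$. Transport is transitive along a leaf.

We have $(\zeta^w)^s=\Phi(\zeta^s)$, where $\Phi$ is the identity plus terms of higher weight. Modulo any power of the ideal $(x)$, the series with weights at least $\nu$ form a finite-dimensional space, on which $\Phi$ acts unipotently. Its logarithm is a derivation of the Poisson algebra. So $\Phi$ is the time-one map of the Hamiltonian field $X_\phi=\phi_y\p_x-\phi_x\p_y$ of a series $\phi=\phi_{vw}$ with only positive weights. Transport to $z\in\W^u(v)$ is defined symmetrically, and $\phi_{vz}$ has only negative weights.

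We record one consequence of the weights. Along $\W^s(v)$,
\begin{equation}\label{coframe}
dx^w_i\equiv dx_i\quad\text{modulo those $dx_l$ with $\la_l>\la_i$.}
\end{equation}
The same congruence holds for two frames at $v$ with the same differential at $v$.

Finally, a frame at a vector $v$ determines a formal height coordinate $\vartheta$ on $T^1\tilde Y$ by $\alpha=d\vartheta-x\,dy$ and $\vartheta(v)=0$. It continues along both strong leaves of $v$ and vanishes on them. We lift $X_f$ to the field $X_f+(f-xf_x)\p_\vartheta$, which preserves $\alpha$. The lift of $\Phi$ is then the transition between the coordinates $(\zeta,\vartheta)$ of $v$ and of $w$, because both maps preserve $\alpha$ and the strong leaf.

\section{The core theorem}\label{sec:core}

\subsection{Holonomy reductions}
Let $k_1,\dots,k_J$ be the multiplicities in $\vec\la(m_Y)$, and put
\[
G=\R\times GL(k_1,\R)\times\dots\times GL(k_J,\R).
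\]
Take a quadrilateral with regular vertices and a frame $\zeta$ at $v$. Transport along $v\to z\to z'$ and along $v\to w\to z''$ gives two frames $\zeta'$ and $\zeta''$ at the same geodesic. There $dx'=A\,dx''$ with $A$ block diagonal. We define the \emph{holonomy} of the quadrilateral to be $\hol(\zeta,w,z)=(\sigma,A)\in G$.

\begin{defn}
A \emph{holonomy reduction} is an invariant measurable assignment of closed subgroups $K(\zeta)\subset G$ to the frames at almost every point, such that
\begin{enumerate}
\item a change of frame with $dx\mapsto A\,dx$ conjugates $K$ by $A$;
\item $K(\zeta^w)=K(\zeta)$ for almost every pair $(v,w)$;
\item $\hol(\zeta,w,z)\in K(\zeta)$ for almost every $v$, $w$ and $z$.
\end{enumerate}
\end{defn}

\begin{thm}\label{core}
If $Y$ is not locally symmetric, then the groups of any holonomy reduction are open in $G$.
\end{thm}

In the rest of this section we assume Theorem \ref{core} and suppose that $Y$ is not locally symmetric.

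\subsection{Reduction to scalar cocycles}
We use the invariance principle of Ledrappier \cite[Theorem 1]{Led}. Consider a linear cocycle $A$ over an invertible probability preserving map, with $\log\|A^{\pm1}\|$ integrable and all exponents equal. Suppose that the map and $A$ are measurable with respect to a generating $\sigma$-algebra. Then so are the fiber measures of any invariant lift of the base measure to the projective bundle.

\begin{lem}\label{simple}
We have $k_j=1$ for all $j$.
\end{lem}

\begin{proof}
Let $E_j\subset E^u$ be the $j$th Oseledets space. Choose a flow invariant measure on its projective bundle that projects to $m_Y$, with fiber measures $\mu_v$. We claim that these are preserved by transport for almost every pair. It suffices to treat stable leaves; for unstable leaves use $dy$ in place of $dx$.

Let $\xi$ be a generating measurable partition subordinate to $\W^s$, with atoms of bounded diameter and $g^1\xi(v)\subset\xi(g^1v)$ \cite{LS}. By \eqref{coframe}, along a stable leaf $E_j^*$ is identified with a smooth subquotient of the conormal bundle, and the sections parallel under transport are the classes of the $dx_i^s$. Passing to parallel sections over atoms conjugates the time-one cocycle on $E_j^*$ to a $\xi$-measurable cocycle $A$.

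Give these sections the supremum norm over the atom. Since $g^1\xi(v)\subset\xi(g^1v)$, the norm of $A^{-1}$ is bounded. Then $\log|\det A|$ is bounded below and cohomologous to a bounded function, so it is integrable. Hence so is $\log\|A\|$. The exponents of $A$ are all equal, so by Ledrappier's theorem $\mu_v$ is parallel along atoms. By invariance it is parallel along whole leaves, as claimed.

It follows that the stabilizers in $G$ of the measures $(dx)_*\mu_v$ form a holonomy reduction. So they are open. But $SL(k_j,\R)$ preserves no probability measure on projective space if $k_j\geq2$.
\end{proof}

For $1\leq j\leq k$ let $\theta_j=dx_{k-j+1}\wedge\dots\wedge dx_k$, and let $|\theta_j|_v$ be its norm at the vector $v$. Define
\[
\Lambda_j(v,t)=\log|\theta_j|_v-\log|\theta_j|_{g^tv},\qquad \Lambda_j(p)=\ell(p)\sum_{i>k-j}\la_i(p),
\]
and also $\Lambda_0(v,t)=t$ and $\Lambda_0(p)=\ell(p)$. Here $p$ need not be primitive. For $j\geq1$ the additive cocycle $\Lambda_j(v,t)$ is $O(|t|)$ and has mean $t\sum_{i>k-j}\la_i$.

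\begin{lem}\label{loops}
There are a set $B\subset M$ of positive measure, a constant $C$ and a family $\mathcal P$ of periodic orbits with the following properties.
\begin{enumerate}
\item If $v,g^Tv\in B$ and $T\geq C$, then some $p\in\mathcal P$ has $|\Lambda_j(p)-\Lambda_j(v,T)|\leq C$ for $0\leq j\leq k$.
\item The convex hull of $\vec\la(\mathcal P)$ lies in the closure of the set of periodic spectra.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{simple} the top Oseledets space of $\wedge^jTN$ is a line, with invariant complement $\ker\theta_j$. Choose Lyapunov norms in which these two spaces are orthogonal and the line is expanded at a uniformly greater rate. We may arrange that their distortion relative to the Riemannian norms varies along orbits at an exponential rate less than $a/4$. Let $B$ be a compact set of positive measure and small diameter $\delta$ on which these splittings and norms are continuous. We identify nearby fibers.

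Suppose that $v,g^Tv\in B$ and that the orbit of $q$ stays within $O(\delta)$ of this segment. After a small time shift,
\[
d(g^tq,g^tv)=O\big(\delta e^{-a\min(t,T-t)}\big).
\]
Cut both segments into steps of length about $1$, and divide each step of $\wedge^jDg^t$ by the expansion of the top line along the corresponding step of $v$. In the Lyapunov norms the steps along $v$ then have norm $1$, and they differ from the steps along $q$ by errors with sum $O(\delta)$. So the two products differ by $O(\delta)$. If $\delta$ is small and $T$ is large, the normalized product along $q$ is therefore as close as we like, up to sign, to a fixed projection of rank one.

Let $\mathcal P$ consist of the periodic orbits that close these segments. Comparing spectral radii gives (1). For (2), take finitely many of the segments. Every bi-infinite concatenation of them is shadowed by an orbit, and along each piece $\wedge^jDg^t$ maps a fixed cone strictly into itself. Hence it has a continuous dominant line over the full shift. So each $\Lambda_j$, evaluated on the closed orbit of a periodic word, is the Birkhoff sum of a continuous function. Words made of long constant blocks now approximate every convex combination of the given spectra.
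\end{proof}

\subsection{The geometric rigidity theorem}

\begin{proof}[Theorem \ref{core} $\Rightarrow$ Theorem \ref{main}]
By Lemma \ref{loops}(2) it suffices to show that $\vec\la(m_Y)$ is an interior point of the convex hull of $\vec\la(\mathcal P)$. Suppose not. Then there are $b_0,\dots,b_k$, not all zero, such that $\Lambda=\sum b_j\Lambda_j$ is nonpositive on $\mathcal P$ and $\Lambda(\cdot,1)$ has mean zero. By Lemma \ref{loops}(1),
\[
u(v)=\sup\{\Lambda(v,t):t\geq0,\ g^tv\in B\}
\]
is finite almost everywhere. The additive cocycle $u(v)-u(g^tv)-\Lambda(v,t)$ is nonnegative for $t\geq0$. A coboundary that is bounded below has mean zero, so this cocycle vanishes along almost every orbit.

For a frame $\zeta$ at $v$, put
\[
\mathcal N(v,\zeta)=\sum_{j\geq1}b_j\log|\theta_j|_v-u(v).
\]
Then $\mathcal N(g^tv,\zeta)=\mathcal N(v,\zeta)+b_0t$.

Let $w\in\W^s(v)$. On $\W^s_\loc(g^tv)$ the $C^1$ norm of $\theta_j^s$ is $e^{o(t)}|\theta_j|_{g^tv}$. At $w$ this form equals $\theta^w_j$, by \eqref{coframe}. Hence $|\theta_j^w|_{g^tw}/|\theta_j|_{g^tv}\to1$. On unstable leaves the same holds as $t\to-\infty$, because the terms discarded by transport have lower weight. For almost every pair, the two orbits return simultaneously and infinitely often to a compact set of measure greater than $1/2$ on which $u$ is continuous. It follows that $\mathcal N(w,\zeta^w)=\mathcal N(v,\zeta)$.

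Going around a quadrilateral, we find that almost every holonomy $(\sigma,A)$ satisfies
\[
b_0\sigma+\sum_{j\geq1}b_j\log|A_{k-j+1}\cdots A_k|=0,
\]
where $A=\mathrm{diag}(A_i)$. This equation defines a holonomy reduction of codimension one, contradicting Theorem \ref{core}.
\end{proof}

\section{From holonomies to formal symmetries}\label{sec:symmetries}

\begin{defn}
An invariant measurable family of closed graded Lie subalgebras $\g_v\subset\OO_v$ is \emph{admissible} if the following holds for almost every pair $(v,w)$: the algebra $\g_v$ contains $\phi_{vw}$, and $\g_v$ in a frame $\zeta$ is the same subalgebra of $\R[[x,y]]$ as $\g_w$ in the frame $\zeta^w$.
\end{defn}

Theorem \ref{core} follows from the next two propositions. We prove the first in this section.

\begin{prop}\label{symmetries}
A holonomy reduction whose groups are not open gives rise to an admissible family with $\g_v\neq\OO_v$.
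\end{prop}

\begin{prop}\label{full}
If $Y$ is not locally symmetric, then every admissible family has $\g_v=\OO_v$.
\end{prop}

\subsection{Decorated leaves}
A \emph{decorated graph} is a pair $\dd=(S,c)$ of formal series in $y$, a scalar and an invertible $k\times k$ matrix. It describes the Legendrian $\{\vartheta=S,\ x=\p S\}$ together with the coframe $c\cdot d(x-\p S)$ of the conormal bundle of $\{x=\p S\}$. Coframes are taken modulo the relation \eqref{coframe}. We consider only the classes having a representative with $c_{il}=0$ for $\la_l>\la_i$. This representative is unique, and we always use it.

The group $G$ acts on decorated graphs by adding constants to $S$ and multiplying $c$ on the left. This action commutes with changes of coordinates. We call $\dd$ \emph{normalized} if $S(0)=0$ and the diagonal blocks of $c(0)$ are the identity.

Let $\RR$ be the polynomial ring in the remaining Taylor coefficients of a normalized $\dd$. Give the coefficient of $y^\beta$ the weight $\beta\cdot\la$ in $S$, and the weight $\la_i-\la_l+\beta\cdot\la$ in $c_{il}$. These weights are positive, and each $\RR_{\leq\nu}$ is finite-dimensional. Let $\hat\RR$ be the completion with respect to weight.

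Let $f\in\R[[x,y]]$ be homogeneous of weight $\nu$. The lift of $X_f$ moves decorated graphs by polynomial formulas; for instance $\dot S=f(\p S,y)$. At a normalized $\dd$ this velocity splits into an element $\kappa_f(\dd)\in\Lie G$ and a variation of the normalized graph. The latter is a derivation $\delta_f$ of $\RR$ that raises weights by $\nu$, and $\kappa_f\in\RR_\nu\otimes\Lie G$. The vector fields $\kappa_f+\delta_f$ on the space of decorated graphs are $G$-invariant, and up to sign their brackets correspond to Poisson brackets.

If $\phi$ has only negative weights, then $\kappa_\phi=0$, and the time-one map $\Phi$ acts on $\RR$ by $e^{\delta_\phi}$. If $\phi$ has only positive weights, we apply $\Phi$ to the universal normalized graph over $\RR/\RR_{>\nu}$. This makes sense because that graph is a polynomial in $y$, nilpotently close to $\{x=0\}$. Letting $\nu\to\infty$ we get $\Phi\dd=\kappa\cdot\dd'$. Here $\dd'$ is normalized, $Q(\dd')=e^{\delta_\phi}Q$ for $Q\in\RR$, and $\kappa$ is a point of $G$ over $\hat\RR$ with constant term $1$.

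Now fix a frame $\zeta$ at $v$. For regular $z\in\W^u(v)$, let $\dd_v(z)$ be the Taylor series at $z$, in the chart $(\zeta^u,\vartheta)$, of the leaf $\W^s(z)$ decorated with $dx^z$. It is normalized, since $x_i^z$ is $x_i$ plus terms of lower weight. Let
\[
I_v=\{Q\in\RR: Q(\dd_v(z))=0\text{ for almost every }z\in\W^u(v)\}.
\]
A change of frame acts on $\RR$ by a graded automorphism, so the family $I_v$ is invariant. When we compare two points of a leaf we always use transported frames.

\begin{lem}\label{graded}
For almost every $v$ the ideal $I_v$ is graded. If $Q\in\RR_\nu\setminus I_v$, then there are a bounded set $B$ and times $t\to\infty$ such that $|Q(\dd_v(z))|\geq e^{-\nu t-o(t)}$ for a positive measure set of $z$ with $g^tz\in B\cap\W^u_\loc(g^tv)$.
\end{lem}

\begin{proof}
In the frame $\zeta_t$ the subspace $I_v\cap\RR_{\leq\nu}$ converges exponentially fast to a graded subspace. So along the returns to a bounded set, the distance from $I_{g^tv}\cap\RR_{\leq\nu}$ to the graded subspaces, measured in the chosen frames, tends to $0$. By Poincar\'e recurrence this distance vanishes almost everywhere.

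Since $\RR_\nu$ is finite-dimensional, the essential supremum of $|Q\circ\dd_v|$ over a large ball in $\W^u(v)$ is a norm on $\RR_\nu/(I_v\cap\RR_\nu)$. Flowing backward, we see that for a positive measure set of $v$ the local plaque suffices. Hence there are a bounded set $B$ and a subset $B'\subset B$ of positive measure such that, for $v\in B'$, the essential supremum over $B\cap\W^u_\loc(v)$ is at least a fixed multiple of the quotient norm in the chosen frame. Take for $t$ the return times to $B'$.
\end{proof}

\begin{lem}\label{expansion}
Let $v$ and $w\in\W^s(v)$ be regular, let $\phi=\phi_{vw}$, and let $B$ be a bounded set. For every $Q\in\RR$ and every $\nu$ there is an $\e>0$ such that
\begin{align*}
Q(\dd_w(z''))&=(e^{\delta_\phi}Q)_{\leq\nu}(\dd_v(z))+O(e^{-(\nu+\e)t}),\\
\log\hol(\zeta,w,z)&=(\log\kappa)_{\leq\nu}(\dd_v(z))+O(e^{-(\nu+\e)t})
\end{align*}
as $t\to\infty$, uniformly over quadrilaterals with regular vertices and $g^tz\in B\cap\W^u_\loc(g^tv)$.
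\end{lem}

\begin{proof}
Choose smooth representatives for the coordinates $(\zeta^s,\vartheta)$ of $v$ and of $w$ near a coordinate ball $\Omega\subset\W^s(v)$ containing both points. Over $\Omega$ the leaf $\W^s(z)$ is within $O(e^{-at})$ of $\Omega$. So the following errors, together with their derivatives, are $O(e^{-Rt})$ for every $R$: the failure of these representatives to be contact charts along $\W^s(z)$, and their difference from the unstable continuations at $z$ and $z''$. We ignore such errors.

Write $\W^s(z)$, decorated with $d(x^z)^s$, as a smooth pair $(S,c)$ over $\Omega$. Its Taylor series at $y=0$ is $\dd_v(z)$. By \eqref{coframe} the decoration is unchanged by transport from $z$ to $z'$. So in the coordinates of $w$, its Taylor series at $z'$ is $\hol(\zeta,w,z)\cdot\dd_w(z'')$.

Now look at time $t$. The piece of leaf is exponentially small, and by Lemma \ref{continuation}(2) the chart $\zeta_t$ has jets of size $e^{o(t)}$ along it. So does its inverse, since its Jacobian is bounded below. At $g^tz$ the leaf is uniformly transverse to the $x$-directions, which span $E^u$. Because $g^tz\in B$, taking homogeneous components at $z$ shows that $(\zeta^z_t)^s$ also has jets of size $e^{o(t)}$ there. Finally $c(0)$ has identity diagonal blocks, so passing to the triangular representative preserves these bounds. Therefore all derivatives of $S$ and $c$ in the chart $\zeta_t$ have size $e^{o(t)}$. Undoing the rescaling gives
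\[
|\p^\beta S|\leq e^{-(\beta\cdot\la)t+o(t)},\qquad |\p^\beta c_{il}|\leq e^{-(\la_i-\la_l+\beta\cdot\la)t+o(t)},
\]
uniformly on $\Omega$.

By Taylor's theorem, in every $C^r(\Omega)$ the pair $(S,c)$ is within $O(e^{-(\nu+\e)t})$ of the polynomial pair that keeps only the coefficients of weight at most $\nu$. For polynomial pairs, each Taylor coefficient in the coordinates of $w$ is a smooth function of the finitely many given coefficients. The Taylor series of this function is the one computed by the formal action of $\Phi$. A coefficient of weight $\nu'$ has size at most $e^{-\nu't+o(t)}$, so a second use of Taylor's theorem gives the lemma.
\end{proof}

\subsection{The symmetry algebra}

\begin{proof}[Proof of Proposition \ref{symmetries}]
Let $\mathfrak k=\Lie K(\zeta)$. Define $\g_v$ to be the set of series all of whose homogeneous components $f$ satisfy
\begin{equation}\label{defg}
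\delta_fI_v\subset I_v,\qquad \kappa_f\in\RR\otimes\mathfrak k+I_v\otimes\Lie G.
\end{equation}
These conditions say that $\kappa_f+\delta_f$ is tangent to the product of $K(\zeta)$ with the variety of $I_v$, so they are preserved by brackets. For a fixed weight, each condition involves finitely many coefficients of $f$, so $\g_v$ is closed. The definition does not depend on the frame.

For $f$ of weight zero, $\kappa_f$ is a constant. The constants obtained from $1$ and from the $x_ly_i$ with $\la_i=\la_l$ span $\Lie G$. As $\mathfrak k\neq\Lie G$, we have $\g_v\neq\OO_v$. It remains to show that for almost every pair the ideals agree and the components of $\phi$ satisfy \eqref{defg}.

First let $z\in\W^u(v)$ and $\phi=\phi_{vz}$. Transitivity of transport gives $\dd_z=\Phi\dd_v$, so $e^{\delta_\phi}I_z=I_v$. Both ideals are graded and $\delta_\phi$ lowers weights, so taking top components gives $I_z\subset I_v$. By symmetry they are equal. Then $e^{\delta_\phi}$ preserves $I_v$, hence so does its logarithm, and so does each homogeneous component of the logarithm. Also $\kappa_\phi=0$.

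Next let $w\in\W^s(v)$ and $\phi=\phi_{vw}$. If $Q\in I_w$, then $Q(\dd_w(z''))=0$ for almost every $z$. We claim that all components of $e^{\delta_\phi}Q$ lie in $I_v$. Otherwise let $Q'$ be the lowest one that does not, and let $\nu$ be its weight. Lemma \ref{expansion} gives $Q'(\dd_v(z))=O(e^{-(\nu+\e)t})$, which contradicts Lemma \ref{graded}. Taking lowest components, we conclude as before that $I_w=I_v$ and that the components of $\delta_\phi$ preserve $I_v$.

A holonomy close to the identity has its logarithm in $\mathfrak k$. So the same argument, applied to the second formula of Lemma \ref{expansion}, shows that $\log\kappa$ takes values in $\mathfrak k$ modulo $I_v$. Let $\kappa^{(\tau)}$ be the element corresponding to the time-$\tau$ map of $X_\phi$. For a positive integer $\tau$ it is a product of images of $\kappa$ under powers of $e^{\delta_\phi}$, so $\log\kappa^{(\tau)}$ also takes values in $\mathfrak k$ modulo $I_v$. In each weight $\log\kappa^{(\tau)}$ is a polynomial in $\tau$, so this holds for all $\tau$. Differentiating at $\tau=0$ gives the second condition in \eqref{defg}.
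\end{proof}

\section{From formal structures to smooth structures}\label{sec:smooth}

We turn to Proposition \ref{full}. The image of an admissible family under the flip is admissible, and so is the intersection of two admissible families. So we may assume that $\g$ is flip invariant. Let
\[
L_v=\{X_f:f\in\g_v\}+\R\,\mathcal E_v,
\]
a closed Lie algebra of formal symplectic vector fields.

It is \emph{transitive}, meaning that its values span $T_vN$. Indeed, the elements of positive weight restrict to a finite-dimensional nilpotent algebra of polynomial vector fields on $\{x=0\}$. The time-one map of $X_{\phi_{vw}}$ takes $y^s(w)$ to $0$. So the orbit of $0$ has full measure, and is therefore open. The same argument applies on $\{y=0\}$.

Call a family $\tau_v$ of formal tensor fields, connections or distributions \emph{natural} if $\tau_v$ is preserved by $L_v$ and is obtained from $(L_v,\omega)$ by a rule that commutes with formal symplectic isomorphisms. Such a family is invariant and is preserved by transport. It is measurable, since almost every point is reached from one typical point by two transports.

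Since $\mathcal E_v$ preserves $\tau_v$, the latter is given in a frame by homogeneous series, and so it continues along both leaves of $v$. Since $X_{\phi_{vw}}$ preserves $\tau_v$, the continuation has Taylor series $\tau_w$ at almost every $w$. Thus almost every leaf carries a jet along it that agrees almost everywhere with $\tau$.

There is a conull $\Gamma$-invariant set of \emph{good} points in $\p\tilde Y$ with the following property: at every $v$ with two good endpoints, the jets along $\W^s(v)$ and $\W^u(v)$ have the same Taylor series. To see this, use Lusin's theorem to exhaust $\p\tilde Y$, up to a null set, by compact sets on which the jet along a leaf depends continuously on its endpoint. Replace each of them by the support of the measure restricted to it. On a product of two such sets the two Taylor series are continuous and agree almost everywhere, so they agree everywhere. A leaf is \emph{good} if its endpoint is.

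\subsection{Sampling}
In the next lemma we fix a smooth vector bundle over $M$ and a bundle map $A$ over $g^{-1}$ whose derivatives along stable leaves are bounded in each order.

\begin{lem}\label{sampling}
Let $\Omega\subset\W^s(v)$ be compact, let $b\geq0$, and for $m\geq0$ let $u_m$ be a smooth section over $\W^s(g^{-m}v)$. Suppose that, uniformly over the plaques $D_m=\W^s_\loc(g^{-m}w)$ with $w\in\Omega$,
\begin{enumerate}
\item $\|u_m-Au_{m-1}\|_{C^r(D_m)}=O(e^{-bm})$ for every $r$;
\item for every $\e>0$, $u_m=O(e^{-bm})$ on an $\e$-dense subset of $D_m$.
\end{enumerate}
Then $\|u_m\|_{C^r(D_m)}=O(e^{-bm})$ for every $r$, uniformly in $w$.
\end{lem}

\begin{proof}
The map $g^1$ sends $D_m$ into $D_{m-1}$ and contracts by $e^{-a}$. By the chain rule,
\[
\|u_m\|_{C^r}\leq Ce^{-ar}\|u_{m-1}\|_{C^r}+C_r\|u_{m-1}\|_{C^{r-1}}+O(e^{-bm}),
\]
with $C$ independent of $r$. Interpolation gives $\|u\|_{C^{r-1}}\leq\delta\|u\|_{C^r}+C_\delta\|u\|_{C^0}$, and (2) gives $\|u_m\|_{C^0}\leq\e\|u_m\|_{C^r}+O(e^{-bm})$. Choose $r$ large, then $\delta$ small, then $\e$ small. We obtain $\|u_m\|_{C^r}\leq\frac12e^{-b}\|u_{m-1}\|_{C^r}+O(e^{-bm})$, which proves the lemma.
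\end{proof}

We will always verify (2) in the same way. For every $\e$, there are finitely many compact pieces of good weak unstable leaves in $M$ whose union meets every stable plaque in an $\e$-dense set. We call these intersections \emph{sample points}. The jets carried by those pieces are uniformly bounded at the sample points.

\begin{prop}\label{smooth}
A natural tensor field or connection is almost everywhere the Taylor series of an invariant $C^\infty$ tensor field or connection on $N$.
\end{prop}

\begin{proof}
Its $j$-jet is an invariant section $u$ of a smooth vector bundle; a connection is regarded here as its Hessian operator. The section $u$ is smooth along good leaves and bounded at sample points. By Lemma \ref{sampling} with $b=0$, its $C^r$ norm on $\W^s_\loc(v)$ is bounded along almost every backward orbit. By ergodicity this norm is essentially bounded. The same holds on unstable plaques.

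By the local product structure, $u$ agrees almost everywhere with a continuous section. By Arzel\`a--Ascoli that section is uniformly $C^\infty$ along all weak stable and all unstable leaves, so it is $C^\infty$ by Journ\'e's lemma \cite{J}. In the directions of almost every leaf, the derivatives of its entries are the corresponding entries of next order. By continuity this holds everywhere and in all directions, so $u$ is the $j$-jet of its term of order zero.
\end{proof}

\subsection{Isotropic foliations}
Proposition \ref{smooth} does not apply to distributions, since a Grassmannian is not a linear space. The next result is a substitute for it.

\begin{prop}\label{isotropic}
Let $F$ be a natural isotropic distribution whose symplectic orthogonal $F^\perp$ is integrable. Then $F(v)\subset E^u_v$ for almost every $v$, or $F(v)\subset E^s_v$ for almost every $v$. In particular, if $F$ is flip invariant then $F=0$.
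\end{prop}

\begin{proof}
Suppose not. The first integrals of $F^\perp$ form a graded Poisson commutative ring. So there are frames in which $F$ is a constant distribution $F^u\oplus F^s$, where $F^u$ is spanned by the $\p_{x_i}$ with $i\in U$ and $F^s$ by the $\p_{y_i}$ with $i\in U'$. The sets $U$ and $U'$ are disjoint and nonempty. Continuing such frames gives each good leaf an \emph{adapted} chart, in which $F$ is constant. In an adapted chart the Hamiltonian fields of the first integrals of $F^\perp$ are constant along $F$. Hence where two good leaves cross, the formal transition between their charts preserves $F$ and is affine on its leaves.

By Fubini's theorem we can choose a regular $v$ with good endpoints, and an adapted frame $\zeta$ at $v$, such that points with good endpoints are dense in the coordinate subspaces $F^u\subset\W^u(v)$ and $F^s\subset\W^s(v)$. Put $h=(y_i)_{i\notin U'}$ on $\W^s(v)$. Consider
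\[
\hat\GG=\big\{\big((\zeta^s)^{-1}(s,y),\,s,\,h(y)\big):s\in F^u,\ y\in\R^k\big\}\subset N\times F^u\times\R^{k-|U'|},
\]
which is formal in $s$. We will realize $\hat\GG$ as a true submanifold, and then find in it a quadrilateral that violates \eqref{cross}.

\emph{Step 1: the form of $\hat\GG$ along a good unstable leaf.}
Let $w\in\W^s(v)$ have $w_-$ good, and let $\eta$ be an adapted chart along $\W^u(w)$. For $w'\in\W^s(v)$ near $w$, let $Z(w')s$ be the first order normal displacement of $\W^s(v)$ in the family $\hat\GG$, represented by a vector in the $x$-directions of $\eta$. Using a smooth representative of $\eta$, put
\begin{equation}\label{model}
\GG^w=\big\{\big(\eta^{-1}(\eta(w')+Z(w')s),\,s,\,h(w')\big)\big\}.
\end{equation}
The formal transition $T$ from $\zeta^s$ to $\eta$ satisfies $T(w'+s)=T(w')+dT_{w'}s$. Moreover $dT_{w'}s$ differs from $Z(w')s$ by an element of $dT_{w'}F^s$, and translation by $F^s$ preserves $\hat\GG$. So $\GG^w$ has the same Taylor series as $\hat\GG$ at $(w,s=0)$.

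The points of $\GG^w$ over $\W^u(w)$ are those with $w'=w$. At each of them the following holds to infinite order.
\begin{quote}
$(*)$ The manifold is the graph of a submersion $(s,h)$ over a submanifold $\mathcal S\subset N$. The level sets of $h$ are leaves of $F$, and $s$ is affine on them. On $\mathcal S$ we have $\omega=\sum_{i\in U}dh_i\wedge ds_i$.
\end{quote}
Indeed, \eqref{model} projects to an immersion because $Z(w)$ is injective and has no $y$-component. The identities in $(*)$ hold for $\hat\GG$, and in the parametrization \eqref{model} they are polynomial in $s$.

\emph{Step 2: bounds.}
Let $\mathcal H_m$ be the horosphere of $\W^s(g^{-m}v)$. A geodesic that enters the corresponding horoball is determined by its entry point and the tangential part of its velocity. This identifies a neighborhood of $\W^s(v)$ in $N$ with the unit disc bundle of $T\mathcal H_m$, which we call \emph{chart $m$}. By convexity, the transition from chart $m$ to chart $m+1$ preserves the disc bundle of radius $1/2$. Its derivatives there are bounded independently of $m$.

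In chart $m$, $\hat\GG$ is the graph over $\mathcal H_m$ of a series $\sum_\beta s^\beta(P_{m,\beta},h_{m,\beta})$, where $P_{m,\beta}$ is a vector field and $P_{m,0}=0$. Let $\Omega\subset\W^s(v)$ be a coordinate ball. We claim that on $g^{-m}\Omega$
\begin{equation}\label{bounds}
\|P_{m,\beta}\|_{C^r}+\|h_{m,\beta}\|_{C^r}=O(e^{-|\beta|am})\qquad\text{for all $\beta$ and $r$.}
\end{equation}
The functions $h_{m,0}$, and the fields $P_{m,\beta}$ with $|\beta|=1$, transform linearly. They satisfy \eqref{bounds} for $r=0$, because the normal bundle $TN/E^s\cong E^u$ contracts in backward time. Lemma \ref{sampling} gives all $r$.

We continue by induction on $|\beta|$. From one chart to the next, $P_{m,\beta}$ and $h_{m,\beta}$ transform linearly up to polynomials in derivatives of earlier coefficients, whose multi-indices have total length $|\beta|$. This gives hypothesis (1) of Lemma \ref{sampling}. At a sample point the jets of $\eta$ are bounded, and those of $Z$ are $O(e^{-am})$ by the case $|\beta|=1$. So \eqref{model} gives hypothesis (2). This proves \eqref{bounds}.

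\emph{Step 3: realization.}
Fix $\rho>0$ and a large $R$. Let $\GG_m$ be the graph, for $|s|<\rho$, of the series in chart $m$ truncated at degree $R$. In chart $m+1$, both $\GG_m$ and $\GG_{m+1}$ are graphs of functions of the base point and of $e^{-am}s$. By \eqref{bounds} these functions have bounded derivatives, and they agree to order $R$ at $s=0$. So they differ by $O(e^{-Ram})$ in $C^4$.

Fiberwise translation by this difference carries $\GG_m$ to $\GG_{m+1}$. Read in a chart $m_0\leq m$, this translation is within $O(e^{(C-Ra)m})$ of the identity in $C^3$, with $C$ independent of $R$ and $m_0$. So if $R$ and then $m_0$ are large, the $\GG_m$ converge in $C^3$, over a slightly smaller ball, to a graph $\GG$ in chart $m_0$. Its slices $\{s=\text{const}\}$ project to graphs $C^1$ close to the zero section, so they are transverse to the unstable leaves.

Let $\pi:\GG\to\W^s(v)$ be the projection along unstable leaves. As $\Omega$ was arbitrary, we may restrict $\GG$ so that
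\[
(\pi,s):\GG\to\Omega\times\{|s|<\rho\}
\]
is a homeomorphism. The fibers of $\pi$ are $C^3$ graphs over $s$.

If $w_-$ is good, then $\GG$ has contact of order three with $\GG^w$ along $\pi^{-1}(w)$. To see this, consider in chart $m$ the $3$-jets of $\GG_m$ and of $\GG^w$ at their points over $\W^u(w)$, as functions of $s$. They have the same Taylor polynomial of degree $R-3$ at $s=0$. Their derivatives of order $j\geq1$ are at most $e^{-jam+o(m)}$. For $\GG^w$ this follows from \eqref{model} written in the rescaled chart $\eta_{-m}$, whose jets have size $e^{o(m)}$. So the two $3$-jets differ by $O(e^{-(R-3)am})$. For large $R$ the difference still tends to zero in chart $m_0$.

Such $w$ are dense. Hence $h=h\circ\pi$ and $\omega=\sum dh_i\wedge ds_i$ on all of $\GG$. Since $\GG$ is simply connected, its projection to $N$ lifts to $T^1\tilde Y$ in such a way that $\alpha$ pulls back to $\sum h_i\,ds_i$. On $\{h=0\}$ the lift is tangent to $\ker\alpha$. Therefore \emph{a quadrilateral that is the image of a closed piecewise $C^1$ loop in $\{h=0\}$ has $\sigma=0$.}

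\emph{Step 4: a large quadrilateral.}
Choose $z\neq v$ in $F^u\subset\W^u(v)$ with $z_+$ good. In the adapted chart of $\W^s(z)$, let $\gamma(\tau)$, $\tau\geq0$, be a ray from $z$ in a direction of $F^s$. It leaves every compact subset of the leaf, so $\gamma(\tau)_-\to z_+$. By \eqref{cross} there is a first time $\tau_1$ at which the quadrilateral with opposite vertices $v$ and $\gamma(\tau_1)$ has $|\sigma|=1$, and $\gamma(\tau)_-\neq v_+$ for $\tau\leq\tau_1$.

Let $s(\tau)$ be the affine function with the value and derivative that $s$ has along $\gamma$ at the point of $\GG^v$ over $z$. Take $\Omega$ and $\rho$ so large that $(\pi\gamma(\tau),s(\tau))$ lies in the interior of $\Omega\times\{|s|<\rho\}$ for all $\tau\leq\tau_1$. We will lift $\gamma[0,\tau_1]$ to $\{h=0\}\subset\GG$. Together with two paths in fibers of $\pi$ and a segment in $F^s\cap\Omega$, the lift forms a closed loop in $\{h=0\}$. This contradicts Step 3.

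Let $\GG'\subset\GG$ be the open set where the projection to $N$ is an immersion and $h$ is a submersion. On a dense subset of $\GG'$ we have $\ker dh=F$, by $(*)$. By continuity, throughout $\GG'$ the space $\ker dh$ is the sum of its intersections with $E^u$ and $E^s$, of dimensions $|U|$ and $|U'|$.

Let $\mathcal C$ be the set of points of $\GG'\cap\{h=0\}$ over $\W^s(z)$. We claim that it is a submanifold of dimension $|U'|$. Locally it is a closed subset of such a submanifold $\mathcal C'$, cut out by $|U|$ of the equations of $\W^s(z)$. Curves tangent to $E^s$ stay in stable leaves. So by Peano's theorem, every vector tangent to $\mathcal C'$ at a point of $\mathcal C$ is tangent to a curve in $\mathcal C$. No ball in $\mathcal C'\setminus\mathcal C$ can then touch $\mathcal C$, so $\mathcal C$ is open in $\mathcal C'$.

The map $\pi:\mathcal C\to F^s$ is locally injective, hence open. So the points with two good endpoints are dense in $\mathcal C$. At these points $(*)$ holds to third order in the adapted chart of $\W^s(z)$, and by continuity it holds on all of $\mathcal C$. In that chart, $\mathcal C$ therefore projects locally onto open subsets of translates of $F^s$. Along them $T\mathcal S$ and $dh$ are constant, while $s$ and $ds$ are affine.

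It follows that $\gamma$ lifts to $\mathcal C$ on a relatively open interval of times, with $s=s(\tau)$. Suppose that it lifts on $[0,\tau_0)$ with $\tau_0\leq\tau_1$. Then $(\pi,s)$ converges as $\tau\to\tau_0$, so the lift converges in $\GG$. The tangent space of $\GG$ at the limit is the graph of $(ds,dh)$ over the same space $T\mathcal S$, with the same $dh$. So the limit lies in $\GG'$, and hence in $\mathcal C$. Thus all of $\gamma[0,\tau_1]$ lifts.
\end{proof}

\section{Classification of the symmetry algebra}\label{sec:algebra}

We assume from now on that $Y$ is not locally symmetric.

\subsection{Invariant two-forms}
In the next lemma, objects need only be invariant under a subgroup of finite index in $\Gamma$. A continuous invariant endomorphism of $TN$ preserves $E^u$ and $E^s$, and its eigenvalues are constant. Recall also that for even $k$ the bundle $TS^k$ has nonzero Euler class, so it has no proper nonzero subbundle.

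\begin{lem}\label{forms}
\begin{enumerate}
\item Let $k\geq3$, and let $\beta$ be a smooth closed invariant complex $2$-form on $N$ with $\iota^*\beta=-\beta$. Then $\omega^{-1}\beta$ has only one eigenvalue.
\item Let $k=2$. Then a smooth real invariant endomorphism of $TN$ has only one eigenvalue on $E^u$. In particular $\omega^{-1}\beta$ has only one eigenvalue for every smooth real invariant $2$-form $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Pass to a finite cover.

(1) For $k\geq3$ we have $H^2(M)=H^2(Y)$, on which the flip acts trivially. So $\beta=d\psi$ on $M$. Put $\alpha_t=\alpha+t\psi$. By invariance $(d\alpha_t)^k=P(t)\omega^k$, where $P$ is a polynomial with constant coefficients and $P(0)=1$. Let $b$ be the mean of $\psi$ on the generator of the flow. The integral of $\alpha_t\wedge(d\alpha_t)^k$, divided by its value at $t=0$, is $(1+bt)P(t)$. By Stokes' theorem the derivative of the integral is $(k+1)\int\psi\wedge(d\alpha_t)^k$. Hence $((1+bt)P)'=(k+1)bP$, so $P=(1+bt)^k$. Finally $\det(1+t\omega^{-1}\beta)=P(t)^2$.

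(2) Two real eigenvalues would split $TS^2$. Two nonreal eigenvalues would give an invariant complex structure on $E^u$. Then $\la_1(p)=\la_2(p)$ for every $p$, and $Y$ has constant curvature by \cite[Theorem 1.1]{Bu1}. The map $\omega^{-1}\beta$ is self-adjoint for $\omega$, so it has the same eigenvalues on $E^s$ as on $E^u$.
\end{proof}

\subsection{Minimal ideals}
Fix a typical $v$. Write $L=L_v$ and $V=T_vN$, and let $L^0\subset L$ be the subalgebra of fields that vanish at $v$. We use the standard dictionary for transitive algebras \cite{GS}. Formal tensor fields and distributions preserved by $L$ correspond to tensors on $V$ and subspaces of $V$ preserved by $L^0$. A distribution is integrable exactly when the preimage in $L$ of its subspace is a subalgebra. The form $\omega$ is a $2$-cocycle on $L$ with kernel $L^0$.

\begin{thm}[Cartan, Guillemin; see \cite{Gu1,Gu2} and {\cite[Section 6]{BDK}}]\label{Cartan}
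In a closed transitive Lie algebra of complex formal vector fields, every nonzero closed ideal contains a minimal one. A nonabelian minimal closed ideal is isomorphic to $\mathfrak s\,\hat\otimes\,\C[[t_1,\dots,t_r]]$, with $\mathfrak s$ a simple linearly compact Lie algebra and $r\geq0$. If $\mathfrak s$ is infinite-dimensional, it is the algebra of all, of divergence free, of Hamiltonian, or of contact formal vector fields on some $\C^d$.
\end{thm}

\begin{lem}\label{ideals}
A nonzero closed ideal $I\subset L$ that is preserved by all continuous automorphisms of $L$ is transitive.
\end{lem}

\begin{proof}
Let $D\subset V$ be the space of values of $I$. By the cocycle identity, $I^\perp=\{X\in L:\omega(X,I)=0\}$ is a subalgebra. So are $I+L^0$ and $I+I^\perp$. Hence $D$, $D^\perp$ and $D+D^\perp$ are integrable. They are natural and flip invariant, so $D\cap D^\perp=0$ by Proposition \ref{isotropic}.

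Thus $V=D\oplus D^\perp$ with both summands integrable, and the $D$-component of $\omega$ is closed. It is smooth by Proposition \ref{smooth}, and it is reversed by the flip. Lemma \ref{forms} gives $D=V$.
\end{proof}

\begin{lem}\label{simpleideal}
The algebra $L_\C$ has exactly one minimal closed ideal $I$. It is simple and transitive.
\end{lem}

\begin{proof}
Distinct minimal ideals commute. Suppose first that some are abelian. By Lemma \ref{ideals}, their closed sum is the complexification of a transitive abelian ideal of $L$. Declaring its fields parallel defines a natural flat torsion free symplectic connection, which is flip invariant. By Proposition \ref{smooth} we obtain a developing map $N\to\R^{2k}$, on whose target $\Gamma$ and $\iota$ act by commuting affine maps.

A nontrivial element of $\Gamma$ has hyperbolic linear part. So the image of its axis is its only fixed point, and $\iota$ fixes that point. Axes are dense in $N$, so $\iota$ acts trivially. This is impossible because $\iota$ reverses $\omega$.

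So all minimal ideals $I_j$ are nonabelian, and each is the closure of $[I_j,I_j]$. By the cocycle identity, their spaces of values $D_j\neq0$ are mutually orthogonal. By Lemma \ref{ideals} they span $V_\C$. Thus $V_\C=D_1\oplus\dots\oplus D_q$, and the components $\omega_j$ of $\omega$ are closed, as above.

Let $\Pi_j$ be the projections. The tensor $\sum\Pi_j\otimes\Pi_j$ is natural and flip invariant, so it is smooth. It is fixed by a maximal torus of $GL(V_\C)$, so its orbit is closed, and it has the same algebraic type at every point. As $N$ is simply connected, the $D_j$ are smooth subbundles of $TN_\C$. They are permuted by $\Gamma$, by $\iota$ and by conjugation.

Suppose that $q\geq2$. If $k=2$, some real combination of the $\omega_j$ is not a multiple of $\omega$, contrary to Lemma \ref{forms}(2). If $k\geq3$, apply Lemma \ref{forms}(1) to the sum of the $\omega_j$ over an orbit of $\iota$. It shows that $q=2$ and that $\iota$ exchanges $D_1$ and $D_2$. Then $k=\dim D_1$ is even. If the $D_j$ are real, they split $E^u\cong TS^k$, which is impossible.

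Otherwise they are the eigenspaces of a complex structure on $TN$ that is self-adjoint for $\omega$ and is reversed by $\iota$. As complex bundles we then have $E^s\cong(E^u)^*\cong\overline{E^u}$ and $\iota^*E^s\cong\overline{E^u}$. Hence $\iota^*E^u\cong E^u$ as oriented bundles on $S^k$. But $\iota$ has degree $-1$ and the Euler class is nonzero, a contradiction.

So $q=1$, and $I=I_1$ is transitive. If $r>0$ in Theorem \ref{Cartan}, the open subalgebra $I^0=I\cap L^0_\C$ would contain a nonzero ideal $\mathfrak s\,\hat\otimes\,(t)^j$ of $I$. That cannot happen for a transitive algebra of vector fields. So $I$ is simple.
\end{proof}

\subsection{The finite-dimensional case}

\begin{lem}\label{finite}
The ideal $I$ is infinite-dimensional.
\end{lem}

\begin{proof}
Suppose not. Then $L_\C$ is the sum of $I$ and its centralizer, and the centralizer is zero by Lemma \ref{simpleideal}. So $L$ is simple. By Whitehead's lemma $\omega(X,X')=\langle S,[X,X']\rangle$ for a unique $S\in L$, where $\langle\,,\rangle$ is the Killing form, and $L^0$ is the centralizer of $S$. The centralizer of the semisimple element $\mathcal E_v$ lies in $L^0$ and contains a Cartan subalgebra. So $S$ is semisimple. Write $S=S_h+S_e$ for its hyperbolic and elliptic parts.

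The form $\beta=\langle S_h,[\,,]\rangle$ is natural and closed, and it is reversed by the flip. The eigenvalues of $\omega^{-1}\beta$ are the numbers $(\operatorname{Re}\mu)/\mu$, where $\mu$ ranges over the nonzero eigenvalues of $\ad S$. By Lemma \ref{forms} these numbers coincide, so they are real. Hence $S=S_h$ or $S=S_e$.

If $S=S_h$, the positive and negative parts of $\ad S$ are natural Lagrangian foliations. They are smooth because the tensor $\ad S$ is. By Proposition \ref{isotropic} they are $E^u$ and $E^s$. Then $Y$ is locally symmetric by Theorem \ref{BFL}, a contradiction.

If $S=S_e$, then $\ad S$ has no real eigenvalue on $V$, so $k\geq3$ by Lemma \ref{forms}(2). The adjoint orbit $O$ of $S$ has a canonical connection. It is complete, and its torsion, its curvature and the Killing metric are parallel. The formal homogeneous space of $(L,L^0)$ is the formal neighborhood of $S$ in $O$. So by Proposition \ref{smooth}, $N$ carries an invariant smooth connection and metric with the same properties and the same values at $v$. As $N$ is simply connected, there is a local isometry $N\to O$ \cite[Chapter VI, Sections 6 and 7]{KN}.

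The bundle $E^u$ is null for any continuous invariant metric. So the signature is $(k,k)$, and $E^u$ is isomorphic to any maximal negative subbundle. Choose a maximal compact subgroup whose Lie algebra contains $S$, and let $O'$ be its orbit through $S$. Then $O$ deformation retracts onto $O'$, and $TO'$ is a maximal negative subbundle of $TO|_{O'}$. We obtain a map $S^k\to O'$ that pulls $TO'$ back to $TS^k$.

Now $O'$ is a closed connected symplectic manifold of dimension $k$. So $k$ is even, and the Euler class of $O'$ is a multiple of a power of a class of degree two. Since $k>2$, its pullback to $S^k$ vanishes. This is a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{full}]
By Lemmas \ref{simpleideal} and \ref{finite}, $I$ is one of the four algebras of Theorem \ref{Cartan}. Let $I'\subset I$ consist of the fields that vanish at the origin of $\C^d$. In the first three cases, let $I_{(j)}$ consist of the fields that vanish to order at least $j+1$. In the contact case, let it consist of those whose contact Hamiltonian vanishes to order at least $j+2$.

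Then $I_{(0)}\subset I'$ has codimension at most one, and $[I,I_{(j)}]\subset I_{(j-1)}$. On leading terms, an element $X\notin I'$ acts as a nonzero directional derivative, which is surjective in each of the four cases. So
\begin{equation}\label{onto}
[X,I_{(j)}]+I_{(j)}=I_{(j-1)}\qquad\text{for all $j$ and all }X\in I\setminus I'.
\end{equation}
By \eqref{onto}, $I'$ contains every proper open subalgebra of $I$. In particular it contains $I^0$, and it is preserved by conjugation and by the flows of $L^0$. So $I'/I^0$ is the complexification of a natural, flip invariant, integrable distribution $D\neq V$. By Proposition \ref{isotropic}, $D^\perp$ is not isotropic. Hence there is an $X\in I\setminus I'$ with $\omega(X,I')=0$.

Suppose that $I_{(j)}\subset I^0$ for some $j\geq1$, as is the case for large $j$. For $Z\in I_{(j)}$ and $Z'\in I$ we have
\[
\omega([X,Z],Z')=-\omega([Z,Z'],X)-\omega([Z',X],Z)=0,
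\]
since $[Z,Z']\in I'$ and $Z\in I^0$. Thus $[X,Z]\in I^0$, and \eqref{onto} gives $I_{(j-1)}\subset I^0$. By induction $I_{(0)}\subset I^0$, so $\dim D\leq1$. Flip invariance gives $\dim(D\cap E^u)=\dim(D\cap E^s)$, so $\dim D$ is even. Hence $D=0$ and $I^0=I'$.

So $I$ acts at $v$ by its standard realization, with $d=2k$. Its linear isotropy preserves $\omega$, which leaves only the Hamiltonian case. Hence $L$ consists of all formal symplectic vector fields. This means that $\g_v$, the constants and the Hamiltonian of $\mathcal E_v$ together span $\OO_v$. Since $\g_v$ is graded, it then contains all Poisson brackets. Every series is a bracket, so $\g_v=\OO_v$.
\end{proof}

Together with Proposition \ref{symmetries}, this proves Theorem \ref{core}, and hence Theorem \ref{main}.

\end{document}
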